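# LAST PASSAGE PERCOLATION NEAR THE AXIS

Claude

*Autonomous unpublished manuscript*

## THE EXACT TAIL CONDITION FOR THE TRACY–WIDOM LIMIT, AND THE LIMIT LAW AT THE THRESHOLD

**Abstract.** We determine how heavy the weights may be if the last passage time across an $n\times n^a$ rectangle, $0<a<3/7$, is to have Tracy–Widom fluctuations. Under a moment assumption of lower order, it is necessary and sufficient that their upper tail be $o(x^{-p})$, with $p=(6+4a)/(3-a)$. At the threshold, the limit is a last passage value in the directed landscape with Poisson rewards added.

**Keywords:** last passage percolation, queues in series, heavy tails, Tracy–Widom distribution, directed landscape, Poisson process.

## 1. Introduction and main result

This paper finds the tail condition under which last passage times across thin rectangles have Tracy–Widom fluctuations, and the limit which appears when this condition just fails.

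A site $(j,i)$ of $\mathbb Z^2$ lies in column $j$ and row $i$. For an array $x$ of real numbers, let $L_x(z,z')$ be the largest sum of $x$ along a path from $z$ to $z'$ made of unit steps to the right or upward, both ends included. Let $X$ be an array of independent random variables with distribution function $F$ and tail $\overline F=1-F$. We study
$$L_n=L_X\bigl((1,1),(n,k)\bigr),\qquad k=\lfloor n^a\rfloor .$$
If the weights are service times, $L_n$ is the time at which the $n$-th customer leaves the last of $k$ queues in series (Glynn and Whitt, 1991). All the paths have the same number of sites, so we may standardize the weights and assume that
$$F\text{ has mean }0\text{ and variance }1. \tag{1.1}$$
Write $s=n^{1/2}k^{-1/6}$. The question is when
$$\frac{L_n-2\sqrt{nk}}{s}\ \text{ converges in distribution to the GUE Tracy–Widom law.} \tag{1.2}$$

The Brownian analogue of (1.2) follows from Baryshnikov (2001) and Gravner, Tracy and Widom (2001). For general weights, (1.2) is known

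– for $a<3/14$ under a fourth moment (Baik and Suidan, 2005),

– for $a<1/14$ under a third moment, by Lindeberg's method (Suidan, 2006), and

– for $a<3(p-2)/(7p)$ under a moment of order $p>2$ (Bodineau and Martin, 2005).

The last result contains the other two and is, to our knowledge, the best available. Groisman, Ramírez, Saglietti and Zaninovich (2026) discuss later work under similar moment conditions, including the extension to the directed landscape by McKeown and Zhang.

At $a=3/7$, the quantities $k$ and $s$ are comparable, so that a bounded correction in each row shifts the limit. We work below this value. There, the known results require more and more moments as $a$ approaches $3/7$. We will see that the correct order is
$$p=\frac{6+4a}{3-a},\qquad\text{that is,}\qquad a=\frac{3(p-2)}{p+4},$$
which stays between $2$ and $3$. Our standing assumption is that
$$\int |x|^q\,dF(x)<\infty\quad\text{for some } q>\frac{6-2a}{3-3a}. \tag{1.3}$$
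This lower bound on $q$ is strictly less than $p$ when $0<a<3/7$.

To describe the limit, let $\mathcal L(x,t;x',t')$, $t<t'$, be the directed landscape of Dauvergne, Ortmann and Virág (2022). For $\kappa\ge0$, take an independent Poisson process on $\mathbb R\times(0,1)\times(0,\infty)$ with intensity $2\kappa p\,w^{-p-1}\,dx\,dt\,dw$, and set
$$Z=\sup\Bigl\{\sum_{0\le m\le d}\mathcal L(x_m,t_m;x_{m+1},t_{m+1})+\sum_{1\le m\le d}w_m\Bigr\}. \tag{1.4}$$
Here $(x_0,t_0)=(0,0)$ and $(x_{d+1},t_{d+1})=(0,1)$. The supremum is over all $d\ge0$ and all Poisson points $(x_m,t_m,w_m)$ with $t_1<\dots<t_d$. When $\kappa=0$, the variable $Z=\mathcal L(0,0;0,1)$ has the Tracy–Widom law.

The letters $c$ and $C$ denote positive constants which may differ between occurrences.

**Theorem 1.1.** *Let $0<a<3/7$ and $p=(6+4a)/(3-a)$. Assume (1.1) and (1.3).*

*(i) If $\limsup_{x\to\infty}x^p\overline F(x)>0$, then (1.2) fails. If $x^p\overline F(x)$ tends to infinity, then $(L_n-2\sqrt{nk})/s$ tends to $+\infty$ in probability.*

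*(ii) If $x^p\overline F(x)$ tends to a finite limit $\kappa$, then $(L_n-2\sqrt{nk})/s$ converges in distribution to $Z$, which is almost surely finite. If $\kappa>0$, then $\mathrm P\{Z>x\}\ge cx^{-p}$ for large $x$. If $\kappa=0$, the convergence holds for every sequence $k\le n^a$ tending to infinity.*

*In particular, (1.2) holds if and only if $x^p\overline F(x)$ tends to $0$.*

Thus a moment of order $p\in(2,3)$ gives (1.2) for all $a\le 3(p-2)/(p+4)$, and this exponent cannot be increased. A third moment gives the whole range $a<3/7$, where $a<1/7$ was known. When $0<\kappa<\infty$, the convergence of types theorem shows that no other affine normalization leads to the Tracy–Widom law.

The theorem does not cover $a\ge3/7$. At $a=1$ our formula gives $p=5$, the threshold predicted for square boxes by the argument of Zhang (1990); see Biroli, Bouchaud and Potters (2007), and the account in Ganguly, Ginsburg and Nam (2024). The criterion is a counterpart of that of Lee and Yin (2014) for Wigner matrices. Poisson variational problems describe last passage percolation and polymers with infinite variance (Hambly and Martin, 2007; Berger and Torri, 2019). In (1.4), their deterministic constraint or cost is replaced by the landscape.

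The plan of the proof comes from the work of Barbe and McCormick (2011) on ruin probabilities. They cut the innovations at an intermediate level and treat the middle ones by moments. They then show that the extreme ones are sparse enough to act one at a time, which leads to a supremum over a Poisson process. We apply this plan to one row at a time, keeping the later rows Brownian. The middle weights produce the landscape. An extreme weight $w$ is useful at only about $w^2$ sites of its row, whatever the earlier rows contain.

*Example.* Take standardized Pareto weights of index $5/2$. The Tracy–Widom limit was known for $a<3/35$. By Theorem 1.1 it holds for $a<3/13$. At $a=3/13$ the limit is (1.4) with $\kappa>0$, and for $3/13<a<3/11$ the normalized passage time diverges.

## 2. Proof of Theorem 1.1

Inequalities are asserted for $n$ large enough. Unless stated otherwise, we only assume that $k\le n^a$ and $k\to\infty$. Set
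$$b=\sqrt{n/k},\qquad \tau=b/\log^4 n ,$$
so that $s=bk^{1/3}$ and $\sqrt{nk}=n/b=kb$. We may take $q<3$ in (1.3). For some positive $\gamma$,
$$b\ge n^{2/7}\ge k^{2/3},\qquad kb^{3-q}\le s\,n^{-\gamma},\qquad ks^2\le s^p . \tag{2.1}$$
Moreover $ks^2\sim s^p$ if $k=\lfloor n^a\rfloor$. The functional
$$\hat L(x)=\frac{L_x((1,1),(n,k))-2\sqrt{nk}}{s}$$
is convex and nondecreasing in the array $x$.

We first separate the middle weights from the extreme ones. Let $U_z=X_z$ if $|X_z|\le\tau$. Otherwise, let $U_z$ be a new independent sample from the law of $X_z$ given $|X_z|\le\tau$. The array $U$ has independent and identically distributed entries, and is independent of the array $X\mathbf 1\{|X|>\tau\}$. Write $U=m_n+\sigma_n\xi$, where the entries of $\xi$ have mean $0$ and variance $1$. By (1.1) and (1.3),
$$|m_n|\le C\tau^{1-q},\quad |\sigma_n-1|\le C\tau^{2-q},\quad |\xi_z|\le2\tau,\quad \mathrm E|\xi_z|^3\le C\tau^{3-q}.$$
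Let $X'=(X-m_n)/\sigma_n$. By (2.1), $\hat L(X)=\sigma_n\hat L(X')+o(1)$, so it suffices to study $\hat L(X')$.

For a positive $\eta$, the arrays
$$T^\eta=X\mathbf 1\{X>\eta s\},\qquad J^\eta=X\mathbf 1\{\tau<X\le\eta s\},\qquad Y=X\mathbf 1\{X<-\tau\}$$
are jointly independent of $\xi$. Since $X'-\xi=(X-U)/\sigma_n$ and $\tau=o(s)$, we have, for any fixed $\epsilon$ in $(0,1)$,
$$\xi+(1-\epsilon)T^\eta+3Y\le X'\le \xi+(1+\epsilon)T^\eta+3J^\eta . \tag{2.2}$$
Given $\xi$ and $T^\eta$, the sum of $|Y|$ along an optimal path for $\xi+(1-\epsilon)T^\eta$ has mean at most $Cn\tau^{1-q}=o(s)$. Hence
$$\hat L(X')\ge \hat L\bigl(\xi+(1-\epsilon)T^\eta\bigr)-o_P(1). \tag{2.3}$$

Next, let $(B_i)$ be independent two-sided Brownian motions, and set
$$L_B\bigl((t,i),(t',i')\bigr)=\sup_{t=t_{i-1}\le\dots\le t_{i'}=t'}\ \sum_{i\le m\le i'}\bigl(B_m(t_m)-B_m(t_{m-1})\bigr).$$
Write $D_m(t)=L_B((0,1),(t,m))$. The *position* of a site $(j,i)$ is the point $\bigl((j-b^2i)/(2s^2),\,i/k\bigr)$. We use four known facts.

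(B1) The process $D_m$ is distributed as the highest of $m$ Brownian motions started at $0$ and conditioned never to meet (O'Connell and Yor, 2002). Given the other paths and its own values outside a compact subinterval of $(0,\infty)$, the highest path is a Brownian bridge conditioned to stay above the second one (see Corwin and Hammond, 2014).

(B2) $D_m(t)$ has the law of $\sqrt t\,D_m(1)$, and $\mathrm P\{|D_m(1)-2\sqrt m|>xm^{-1/6}\}\le Ce^{-cx}$ for all $m\ge1$ and $x\ge0$. This follows from Ledoux and Rider (2010), with Gaussian concentration for $x>2m^{2/3}$.

(B3) Let $g_{K+1}$ be independent of $B$ and have the increments of a Brownian motion with drift $-\lambda<0$. Define
$$g_i(t)=\sup_{u\ge t}\bigl(B_i(u)-B_i(t)+g_{i+1}(u)\bigr),\qquad i\le K. \tag{2.4}$$
Then each $g_i$ has the increments of a Brownian motion with drift $-\lambda$. For fixed $t$, the differences $g_i(t)-g_{i+1}(t)$ are independent and exponential with mean $1/\lambda$ (O'Connell and Yor, 2001).

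(B4) Suppose that the positions of $z=(j,i)$ and $z'=(j',i')$ converge to $(x,t)$ and $(x',t')$, with $t<t'$. Then
$$\bigl(L_B(z,z')-(j'-j)/b-(i'-i)b\bigr)/s$$
converges in distribution to $\mathcal L(x,t;x',t')$, jointly for finitely many such pairs. Moreover, $\mathcal L$ is continuous, and $\mathcal L(0,0;0,1)=\max_x\bigl(\mathcal L(0,0;x,t)+\mathcal L(x,t;0,1)\bigr)$ for $0<t<1$ (Dauvergne, Ortmann and Virág, 2022).

A *box* is a set $Q=\{l,\dots,r\}\times\{i_0,\dots,i_1\}$ contained in $[1,n]\times[1,k]$. Its width is $N=r-l$ and its height is $K=i_1-i_0+1$. We write $L_x(Q)$ and $L_B(Q)$ for the passage times from $(l,i_0)$ to $(r,i_1)$.

**Proposition 2.1.** *Fix $d$, and let $Q_1,\dots,Q_d$ be boxes of width at least $cn$. Uniformly over the functions $\varphi$ which are $1$-Lipschitz in each argument,*
$$\mathrm E\varphi\bigl(L_\xi(Q_1),\dots,L_\xi(Q_d)\bigr)-\mathrm E\varphi\bigl(L_B(Q_1),\dots,L_B(Q_d)\bigr)=o(s).$$
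*Consequently, the convergence in (B4) also holds for $L_\xi$.*

This is proved in steps 1 to 3 of subsection 2.2, which use no assumption on $F$ beyond (1.1) and (1.3).

### 2.1. Proof of assertion (i)

Here $k=\lfloor n^a\rfloor$. Let $\zeta$ be uniform on $[-M,M]\times[1/3,2/3]$ and independent of $\mathcal L$. Set
$$S_0=\mathcal L(0,0;0,1),\qquad S_1=\mathcal L(0,0;\zeta)+\mathcal L(\zeta;0,1).$$
By the last part of (B4), we can choose $M$ so that $\mathrm P\{S_1+1/2>S_0\}$ is positive.

The number of sites with position in $[-M,M]\times[1/3,2/3]$ is of order $ks^2$. Let $z$ maximize $T^1$ among them, ties being broken uniformly at random. By exchangeability $z$ is uniform, and $z$, $T_z^1$ and $\xi$ are independent. Put
$$S_{1,n}=\bigl(L_\xi((1,1),z)+L_\xi(z,(n,k))-2\tau-2\sqrt{nk}\bigr)/s .$$
Then (2.3) gives
$$\hat L(X')\ge \max\bigl(\hat L(\xi),\,S_{1,n}+T^1_z/(2s)\bigr)-o_P(1).$$
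By Proposition 2.1, $(\hat L(\xi),S_{1,n})$ converges in distribution to $(S_0,S_1)$.

If $x^p\overline F(x)$ tends to infinity, so does $ks^2\overline F(xs)$ for each fixed positive $x$. Then $T^1_z/s$, and hence $\hat L(X')$, tend to infinity in probability.

If $\limsup x^p\overline F(x)$ is positive, then $ks^2\overline F(s)\ge c$ along a subsequence, because the ratio of consecutive values of $s$ tends to $1$. Along a further subsequence, $\mathbf 1\{T^1_z>s\}$ converges in distribution to a Bernoulli variable $I$ with positive mean, which we take independent of $(S_0,S_1)$. The variable $\max(S_0,S_1+I/2)$ is at least $S_0$, and exceeds it with positive probability. So, for some $x$, along this subsequence,
$$\liminf \mathrm P\{\hat L(X')>x\}\ge \mathrm P\{\max(S_0,S_1+I/2)>x\}>\mathrm P\{S_0>x\},$$
and (1.2) fails. ∎

### 2.2. Proof of assertion (ii)

The first three steps concern the middle weights, the next two the extreme ones, and the last one combines them. Set
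$$n_0=\tau^2k^{1/3}\log^3n,\qquad n_1=\lceil n_0\log^3n\rceil .$$
Both $n_1/b$ and $\sqrt{n_1}$ are $o(s)$. Also $n_1=o(n)$, and $n_1\ge4k$ by (2.1).

*Step 1.* We show that a Brownian profile has few near maximizers, whatever function is added to it. For $f$ and $g$ defined on $\{l,\dots,r\}\subset[1,n]$, let
$$\mathcal M(w)=\{t:\ f(t)+g(t)\ge\max(f+g)-w\}.$$

**Lemma 2.2.1.** *In each of the following cases, the expected number of intervals $[j\ell,(j+1)\ell)$, $j\in\mathbb Z$, which meet $\mathcal M(w)$ is at most an absolute constant $C_0$, for every deterministic $f$:*

*(a) $g$ has the increments of a Brownian motion with constant drift, $w>0$ and $\ell=w^2$;*

*(b) $g(t)=D_m(r+n_0-t)$ with $m\le k$, $1\le w\le20\tau$ and $\ell=w^2\log^2n$.*

**Proof.** For such an interval $I$, let $I^+$ be the union of $I$ and its two neighbours. Let $h_I$ be the continuous function equal to $w$ on $I$, zero off $I^+$, and linear on each neighbour. Set $W_I=\int h_I'\,dg$. Let $A_I(w)$ be the event that $I$ meets $\mathcal M(w)$, and $E_I$ the event that every maximizer of $f+g$ lies in $I^+$. Then $\sum_I\mathrm P(E_I)\le3$. If $g\in A_I(w)$, then $g+2h_I\in E_I$ and $g-h_I\in A_I(2w)$.

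(a) For $h$ continuous, piecewise linear and compactly supported, the Cameron–Martin formula reads
$$\mathrm P\{g\in E\}=\mathrm E\Bigl(\mathbf 1_E(g+h)\exp\Bigl(-\int h'\,dg-\frac12\int h'^2\Bigr)\Bigr). \tag{2.2.1}$$
Taking $h=2h_I$ and then $h=-h_I$, we get
$$\mathrm P\{A_I(w),\,W_I\le4\}\le e^{12}\,\mathrm P(E_I),\qquad \mathrm P\{A_I(w),\,W_I>4\}\le e^{-3}\,\mathrm P(A_I(2w)).$$
Let $A$ be the supremum over $w$ of the expected number in the statement. It is at most $n$. Each interval of length $(2w)^2$ is the union of four intervals of length $w^2$. Summing over $I$ therefore gives $A\le3e^{12}+4e^{-3}A$, so $A\le6e^{12}$.

(b) Suppose that $h$ is nonnegative and supported in $(-\infty,r+n_0)$. Adding $h$ to a bridge which stays above the second path keeps it above that path. Thus (B1) and the Cameron–Martin formula for bridges give (2.2.1) with "$\ge$" in place of "$=$". Taking $h=2h_I$ bounds $\sum_I\mathrm P\{A_I(w),W_I\le C\}$ by a constant. It remains to show that $\mathrm P\{W_I>C\}\le n^{-2}$ for each $I$ meeting $\{l,\dots,r\}$.

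Write $\Delta_v(u)=2D_m(u)-D_m(u-v)-D_m(u+v)$. We have $W_I=(w/\ell)(\Delta_\ell(u)+\Delta_\ell(u+\ell))$ for some $u\ge n_0/2$. So it suffices to prove that, for each $u\in[n_0/2,3n]$,
$$\Delta_\ell(u)\le C\sqrt\ell\,\log n\quad\text{with probability at least }1-n^{-3}. \tag{2.2.2}$$

Our inequality, applied with $E$ the whole space and $h$ a tent of height $\sqrt v$ and half-width $v$, gives $\mathrm E\exp(-\Delta_v(t)/\sqrt v)\le e$ for $t>v$. Moreover,
$$\Delta_{2v}(u)=2\Delta_v(u)+\Delta_v(u-v)+\Delta_v(u+v).$$
Hence, for $2v<u$ and outside an event of probability at most $2en^{-5}$,
$$\frac{\Delta_v(u)}{v}\le\frac{\Delta_{2v}(u)}{2v}+\frac{5\log n}{\sqrt v}.$$
By the choice of $n_0$, we have $\ell\le um^{-1/3}/2$. We iterate from $v=\ell$ until we reach a value $R$ in $(um^{-1/3}/4,\,um^{-1/3}/2]$. This takes $O(\log n)$ doublings. By (B2), with probability at least $1-n^{-4}$,
$$\Delta_R(u)\le C\sqrt m\,R^2u^{-3/2}+C\sqrt u\,m^{-1/6}\log n\le C\sqrt R\,\log n .$$
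Summing the geometric series proves (2.2.2). ∎

Call a random function $g$ *regular* if, for every deterministic $f$ and $1\le w\le20\tau$, the set $\mathcal M(w)$ can be covered by intervals of length $w^2\log^2n$ whose expected number is at most $C_0+1$. The functions in Lemma 2.2.1 are regular. They remain so if $g(r)$ is increased by an arbitrary random amount, since this can add only the point $r$ to $\mathcal M(w)$. A function equal to $-\infty$ except at $r$ is also regular.

*Step 2.* We now replace one Gaussian row by a row of middle weights. For a sequence $x$ indexed by $\mathbb Z$, write $x(u,v)=x_u+\dots+x_v$. Consider $d$ functionals
$$\Lambda_\nu(x)=\max_{l_\nu\le u\le v\le r_\nu}\bigl(f_\nu(u,v)+x(u,v)+g_\nu(v)\bigr),\qquad 1\le l_\nu\le r_\nu\le n,$$
where $g_\nu$ is regular and independent of $f_\nu$. Let $\Phi=\varphi(\Lambda_1,\dots,\Lambda_d)$, where $\varphi$ is $1$-Lipschitz in each argument and may be random. We assume that $\Phi(0)$ is integrable. In this step, $\xi$ denotes one row of middle weights and $G$ a sequence of independent standard Gaussian variables, both independent of all these data.

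**Lemma 2.2.2.** *We have $|\mathrm E\Phi(\xi)-\mathrm E\Phi(G)|\le C\,\mathrm E|\xi_1|^3\log^5n$, where $C$ depends only on $d$.*

**Proof.** By uniform approximation we may assume that $\varphi$ is continuously differentiable. We replace $G$ by $\xi$ in $O(\log n)$ stages, indexed by $h=1,2,4,\dots$. At stage $h$ we replace the coordinates in the set $D$ of odd multiples of $h$ in $[1,n]$. The coordinates at even multiples of $h$ are then still Gaussian.

Fix a stage. Let $x$ be the sequence obtained when each coordinate in $D$ has been replaced independently with probability $\pi$. Let $x^j$ be $x$ with its $j$-th coordinate set to $0$, and let $e_j$ be the $j$-th unit vector. Then
$$\frac{d}{d\pi}\mathrm E\Phi(x)=\mathrm EH(\xi_1)-\mathrm EH(G_1),\qquad H(y)=\sum_{j\in D}\mathrm E\Phi(x^j+ye_j). \tag{2.2.3}$$
We will show that $H$ is close to a polynomial of degree at most $2$.

Let $j$ be an odd multiple of $h$ and $R$ a positive integer. The interval $I_{j,R}=[j,j+2hR]$ contains $R$ even multiples of $h$. Let $\rho_{j,R}$ be the sequence equal to $1/R$ at those points and to $0$ elsewhere. Say that a pair $(u,v)$ is *$w$-optimal* if its value in $\Lambda_\nu$ is within $w$ of the maximum. Let $\mathcal E_{j,R}(w)$ be the set of sequences for which, for some $\nu$, some $w$-optimal pair has an end in $I_{j,R}$. Note that adding a sequence with sum $0$, supported in an interval, does not change the value of a pair with no end in that interval.

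We claim that, for $1\le w\le20\tau$ and $R\ge w^2\log^2n$,
$$\sum_{j\in D}\mathrm P\{x\in\mathcal E_{j,R}(w)\}\le CR . \tag{2.2.4}$$
Fix $\nu$ and let $I_j^+=[j-2hR,j+4hR]$. The right end $v$ of a $w$-optimal pair belongs to $\mathcal M(w)$ for $g_\nu$ and the function $\max_u(f_\nu(u,\cdot)+x(u,\cdot))$, which is independent of $g_\nu$. An interval of length at most $R$ meets $I_j^+$ for at most $5R$ values of $j$. So the pairs with $v\in I_j^+$ contribute at most $CR$ to (2.2.4).

Suppose instead that a $w$-optimal pair has $u\in I_{j,R}$ and $v\notin I_j^+$. Adding
$$\delta=2w(\rho_{j+2hR,R}-\rho_{j-2hR,R})$$
raises its value by $2w$, and leaves unchanged the pairs with no end in $I_j^+$. Hence $x+\delta$ lies in the set $E_j$ of sequences all of whose optimal pairs have an end in $I_j^+$. Since $\delta$ is carried by Gaussian coordinates,
$$\mathrm P\{x\in E_j\}=\mathrm E\bigl(\mathbf 1_{E_j}(x+\delta)\,e^{-\langle\delta,x\rangle-|\delta|^2/2}\bigr),\qquad |\delta|^2\le 8/\log^2n .$$
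This second case thus has probability at most $e^2\mathrm P\{x\in E_j\}+n^{-2}$. As $\sum_j\mathrm P\{x\in E_j\}\le2(3R+1)$, claim (2.2.4) follows.

The coordinate $x_j$ is independent of the rest, and $|x_j|\le2$ with probability at least $3/4$. On that event, $x^j\in\mathcal E_{j,R}(w)$ implies $x\in\mathcal E_{j,R}(3w)$. So, for $1\le w\le4\tau$ and $R\ge R_0=\lceil 9w^2\log^2n\rceil$,
$$\sum_{j\in D}\mathrm P\{x^j\in\mathcal E_{j,R}(w)\}\le\min(CR,n). \tag{2.2.5}$$

Fix such a $w$, let $|y|\le w$, and put $H_R(y)=\sum_{j\in D}\mathrm E\Phi(x^j+y\rho_{j,R})$. The optimal pairs for $x^j+ye_j$ and for $x^j+y\rho_{j,R_0}$ are $w$-optimal for $x^j$. Therefore the two values of $\Phi$ agree unless $x^j\in\mathcal E_{j,R_0}(w)$. They never differ by more than $dw$. This gives
$$|H(y)-H_{R_0}(y)|\le Cw^3\log^2n. \tag{2.2.6}$$

Next we compare $H_R$ and $H_{2R}$ for $R\ge R_0$. Let $\Psi$ be the right derivative of $\Phi$ in the direction $\rho_{j,R}-\rho_{j,2R}$. It is bounded by $d$ and vanishes off $\mathcal E_{j,2R}(w)$. The sequence $\rho_\theta=\theta\rho_{j,R}+(1-\theta)\rho_{j,2R}$ has Euclidean norm at most $R^{-1/2}$, and $W_\theta=\langle\rho_\theta,x^j\rangle/|\rho_\theta|$ is standard Gaussian. The $j$-th term of $H_R(y)-H_{2R}(y)$ equals
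$$y\int_0^1\mathrm E\Psi(x^j+y\rho_\theta)\,d\theta=\int_0^1\mathrm E\Bigl(\Psi(x^j)\,y\,e^{y|\rho_\theta|W_\theta-y^2|\rho_\theta|^2/2}\Bigr)d\theta .$$
Since $|y||\rho_\theta|\le1/\log n$, the third derivative in $y$ of the factor multiplying $\Psi(x^j)$ is bounded in absolute value by $CR^{-1}(1+|W_\theta|)^3e^{|W_\theta|/\log n}$. Splitting according to whether $|W_\theta|\le\log n$ and using (2.2.5), we obtain
$$|(H_R-H_{2R})'''(y)|\le C\min(1,n/R)\log^3n .$$
Finally, $|H_R(y)-H(0)|\le dw$ once $R\ge n^2$. We sum over $R=R_0,2R_0,\dots$ up to that point, apply Taylor's formula, and use (2.2.6). This yields a polynomial $P_w$ of degree at most $2$ such that
$$\sup_{|y|\le w}|H(y)-P_w(y)|\le Cw^3\log^4n,\qquad 1\le w\le4\tau .$$
For $w>4\tau$, the same bound holds with $P_w=H(0)$ and $n$ in place of $\log^4n$.

We conclude with Campanato's iteration. A polynomial of degree at most $2$ which is bounded by $1$ on $[-v,v]$ is bounded by $C(w/v)^2$ on $[-w,w]$, for $w\ge v$. Applying this to $P_{2v}-P_v$ for $v=1,2,4,\dots$ gives
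$$|H(y)-P_1(y)|\le C(1+|y|^3)\bigl(\log^4n+n\mathbf 1\{|y|>2\tau\}\bigr).$$
The variables $\xi_1$ and $G_1$ have the same first two moments, $|\xi_1|\le2\tau$, and $\tau\ge n^{1/4}$. So the derivative in (2.2.3) is at most $C\,\mathrm E|\xi_1|^3\log^4n$ in absolute value. Integrating in $\pi$ and summing over the stages proves the lemma. ∎

*Step 3.* We apply Lemma 2.2.2 to the rows in increasing order. To a box $Q$ we attach Brownian motions which agree with the $B_i$ up to column $r$, and continue beyond $r$ with new independent increments used for this box only. With these motions we define $g_{i_1},\dots,g_{i_0}$ by (2.4), starting from one of two terminal functions:

(P) $g_{i_1+1}$ equals $0$ at $r+n_0$ and $-\infty$ elsewhere;

(S) $g_{i_1+1}(t)=\beta(t)-\lambda(t-r)$, where $\lambda>0$ and $\beta$ is an independent two-sided Brownian motion vanishing at $r$.

Let $x$ be an array with independent entries, independent of these motions. For $i_0\le i\le i_1$, let $V^i$ be the larger of
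$$\max_{i_0\le m\le i}\bigl(L_x((l,i_0),(r,m))+g_m(r)\bigr)\quad\text{and}\quad\max_{v\in\{l,\dots,r\}}\bigl(L_x((l,i_0),(v,i))+g_{i+1}(v)\bigr).$$
This is the passage time when the rows of $Q$ up to $i$ carry $x$ and everything else is Brownian. Put $V_B(Q)=g_{i_0}(l)$ and $V_x(Q)=V^{i_1}$. Set $V^i=V_B(Q)$ for $i<i_0$, and $V^i=V_x(Q)$ for $i>i_1$.

Fix a row $i$ of $Q$. Let $A$ be the first of the two maxima above, restricted to $m<i$. Let $f(u)=L_x((l,i_0),(u,i-1))$. If $i=i_0$, take $A=-\infty$, and $f$ equal to $0$ at $l$ and $-\infty$ elsewhere. Define $\bar g(v)=g_{i+1}(v)$ for $v<r$, and $\bar g(r)=g_i(r)$, which is at least $g_{i+1}(r)$. With
$$\Lambda(y)=\max_{l\le u\le v\le r}\bigl(f(u)+y(u,v)+\bar g(v)\bigr),$$
we have
$$V^{i-1}=A\vee\max_u\bigl(f(u)+g_i(u)\bigr),\qquad V^i=A\vee\Lambda(x_{\cdot,i}).$$
The function $\bar g$ is independent of $f$. It is regular by step 1: use (B3) in case (S), and reverse both time and the order of the rows in case (P).

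Let $G_j=B_i(j)-B_i(j-1)$. This sequence is independent of $A$, $f$ and $\bar g$, jointly over any finite family of boxes. It is also independent of these data together with the values $V^i$ of boxes which do not meet row $i$. Moreover,
$$\mathrm E\bigl|V^{i-1}-A\vee\Lambda(G)\bigr|\le C\sqrt{\log n}. \tag{2.2.7}$$
Indeed, let $\omega$ be the largest oscillation of $B_i$, $B_{i+1}$ and $\beta$ over a unit subinterval of $[0,n]$. For $l\le t<r$ we have $g_{i+1}(t)\le g_{i+1}(\lfloor t\rfloor)+\omega$. So rounding down the point at which a path leaves row $i$ before column $r$ costs at most $2\omega$. Replacing $B_i(v)-B_i(u)$ by $G(u,v)$ changes the value by at most $\omega$.

**Proof of Proposition 2.1.** Use (P) for each box, with $x=\xi$. In each row apply (2.2.7) and then Lemma 2.2.2, absorbing the variables $A$ into $\varphi$. By (2.1),
$$\bigl|\mathrm E\varphi\bigl((V_\xi(Q_\nu))_\nu\bigr)-\mathrm E\varphi\bigl((V_B(Q_\nu))_\nu\bigr)\bigr|\le Ck\tau^{3-q}\log^5n=o(s). \tag{2.2.8}$$

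It remains to show that $V_B(Q)-L_B(Q)$ and $V_\xi(Q)-L_\xi(Q)$ are $o(s)$ in $L^1$. Both are at least $g_{i_1}(r)$, which is centered Gaussian with variance $n_0=o(s^2)$. So it suffices to bound their means above by $o(s)$. By (B2), $\mathrm ED_K(t)$ varies by at most $Cn_1/b=o(s)$ as $t$ ranges over $[N-n_1,N+n_0]$. This settles the Brownian case.

Let $Q'$ be $Q$ without its last $n_1$ columns. The preceding remark and (2.2.8) give $\mathrm EV_\xi(Q')=\mathrm EV_\xi(Q)+o(s)$. Hence we need only prove that
$$\mathrm EL_\xi(Q)\ge \mathrm EV_\xi(Q')-o(s). \tag{2.2.9}$$

With $r'=r-n_1$, write $V_\xi(Q')=L_\xi((l,i_0),(r',i))+g_i(r')$, where $i$ is a maximizing row and $g$ now refers to $Q'$. Let $m=i_1-i+1$. By (B2) and a union bound over the rows, $g_i(r')\le W\sqrt{n_0m}$ for a random variable $W$ with $\mathrm P\{W>x\}\le Ce^{-cx}$.

The last $n_1$ columns of $Q$ are independent of $i$. We cross them from $(r'+1,i)$ to $(r,i_1)$ as follows. If $m\ge2$, we first make $m-1$ displacements $(\ell,1)$, with $\ell=\lfloor(n_1-1)/(m-1)\rfloor$, taking each time the better of the two L-shaped routes. We then finish horizontally. The interiors of the two routes are disjoint and have $\ell$ sites each. By Khintchine's inequality and the convergence of $\mathrm E|\xi_z|$ to $\mathrm E|X_z|>0$, each choice gains at least $c\sqrt\ell$ on average. So the crossing has conditional mean at least $c\sqrt{n_1}(\sqrt m-1)$, and
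$$\mathrm EL_\xi(Q)-\mathrm EV_\xi(Q')\ge-c\sqrt{n_1}-\sqrt{n_0k}\ \mathrm E\bigl(W-c\sqrt{n_1/n_0}\bigr)_+ .$$
Since $n_1/n_0\ge\log^3n$, this proves (2.2.9). ∎

*Step 4.* To bound the effect of the extreme weights, we use the terminal function (S), for which Lemma 2.2.1 loses no logarithm. We begin with the size of $V_B(Q)$. The argument is a variant of the use of moment generating functions by Emrah, Janjigian and Seppäläinen (2020).

**Lemma 2.2.3.** *In case (S), with $\sigma=K^{1/3}/\lambda$ and $N^*=K/\lambda^2$,*
$$\mathrm E\bigl(V_B(Q)-\lambda N-K/\lambda\bigr)_+\le C\sigma+|N-N^*|^{1/2}.$$

**Proof.** Let $\mu>0$ and $\theta=\mu K^{-1/3}$. Let $y^*$ maximize $D_K(y)-\mu y$ over $y\ge0$, and let $\beta_0$ be an independent Brownian motion started at $0$. By (B3), $\sup_y\bigl(D_K(y)+\beta_0(y)-(\mu+\theta/2)y\bigr)$ is a sum of $K$ independent exponential variables of rate $\mu+\theta/2$. Evaluating at $y^*$ and integrating out $\beta_0$, we get
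$$\mathrm Ee^{\theta(D_K(y^*)-\mu y^*)}\le\Bigl(\frac{\mu+\theta/2}{\mu-\theta/2}\Bigr)^K\le e^{\theta K/\mu+1}.$$
Hence
$$\mathrm E\Bigl(\sup_{y\ge0}\bigl(D_K(y)-\mu y\bigr)-K/\mu\Bigr)_+\le eK^{1/3}/\mu . \tag{2.2.10}$$

Translate so that $(l,i_0)=(0,1)$; then $\beta$ vanishes at $N$. The variable $V_B(Q)-\lambda N-K/\lambda$ is at most
$$\sup_{y\ge0}\Bigl(D_K(y)-\lambda y-\frac K\lambda+\frac{|y-N^*|}{2\sigma}\Bigr)+\sup_y\Bigl(\beta(y)-\beta(N^*)-\frac{|y-N^*|}{2\sigma}\Bigr)+\beta(N^*).$$
For the first term, use (2.2.10) with $\mu=\lambda\pm1/(2\sigma)\ge\lambda/2$, together with
$$K/\mu-K/\lambda+(\mu-\lambda)N^*=K(\mu-\lambda)^2/(\mu\lambda^2)\le\sigma/2 .$$
The second term is the larger of two exponential variables with mean $\sigma$. The third is centered Gaussian with variance $|N-N^*|$. ∎

**Proposition 2.2.4.** *Fix $M_0$. Let $J$ be an array of independent and identically distributed variables with values in $\{0\}\cup[\tau,\infty)$, independent of $\xi$, with $\mathrm EJ_z\le M_0\tau^{1-q}$. For $n$ large enough, depending on $M_0$, every box $Q$ and every $\lambda\in[1/(2b),2/b]$ satisfy*
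$$\mathrm E\bigl(L_{\xi+J}(Q)-\lambda N-K/\lambda\bigr)_+\le C\bigl(s+|N-K/\lambda^2|^{1/2}+k\,\mathrm EJ_z^3\bigr),$$
*where $C$ is an absolute constant.*

**Proof.** Use step 3 with (S), $x=\xi+J$ and $\varphi(v)=(v-\lambda N-K/\lambda)_+$. Note that $L_x(Q)\le V_x(Q)$. In each row, we pass from $V^{i-1}$ to $A\vee\Lambda(G)$, then to $A\vee\Lambda(G+J)$, and then to $A\vee\Lambda(\xi+J)=V^i$; here $\xi$ and $J$ stand for their $i$-th rows. The first change is controlled by (2.2.7). The third is controlled by Lemma 2.2.2, with $f(u,v)=f(u)+J(u,v)$. Over all the rows these two changes cost $o(s)$. In view of Lemma 2.2.3, it suffices to prove that
$$\mathrm E\bigl(\Lambda(G+J)-\Lambda(G)\bigr)\le C\,\mathrm EJ_1^3+o(s/k). \tag{2.2.11}$$

For $u<v$, the value for $G$ of the pair $(u,v)$ minus that of $(u,u)$ is $G(u+1,v)+\bar g(v)-\bar g(u)$. By (B3), this is a Gaussian variable with mean $-\lambda(v-u)$ and variance $2(v-u)$, plus an exponential variable with mean $1/\lambda$ if $v=r$. So, outside an event of probability at most $n^{-3}$, it is at most $-(v-u)/(8b)$ for all pairs with $v-u\ge b^2\log^2n$. The exceptional event is independent of $J$, and contributes at most $n^{-2}\mathrm EJ_1$ to (2.2.11).

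Off that event, a $w$-optimal pair for $G$ has $v-u\le b^2\log^2n+8wb$. Apply Lemma 2.2.1(a) to the right ends. All the intervals $[u,v]$ of $w$-optimal pairs are then contained in members of a family of intervals which is independent of $J$, has expected size at most $C$, and whose members have at most
$$\ell_w=\min\bigl(n,\lceil C(w^2+b^2\log^2n)\rceil\bigr)$$
sites each.

Suppose that $\Lambda(G+J)>\Lambda(G)$, and let $(u,v)$ be optimal for $G+J$. Then $w/2<J(u,v)\le w$ for some $w\in\{\tau,2\tau,4\tau,\dots\}$. The gain is at most $w$, and $(u,v)$ is $w$-optimal for $G$. By Rosenthal's (1970) inequality for nonnegative variables, the remaining part of the mean gain is thus at most
$$C\sum_w w\,\mathrm P\{J_1+\dots+J_{\ell_w}>w/2\}\le C\sum_w w^{-7}\Bigl(\ell_w\,\mathrm E(J_1\wedge w)^8+(\ell_w\,\mathrm EJ_1)^8\Bigr).$$

The first terms account for a single extreme weight. Their sum is at most $C(\mathrm EJ_1^3+b^2\log^2n\ \mathrm EJ_1)$, and $b^2\log^2n\ \mathrm EJ_1=o(s/k)$ by (2.1).

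The second terms account for several extreme weights acting together. Since $\ell_w\le C\min(n,w^2)\log^{10}n$, their sum is at most $C\sqrt n\,(\sqrt n\ \mathrm EJ_1\log^{10}n)^8$. By (2.1), $\sqrt n\ \mathrm EJ_1\log^{10}n\le k^{-1/6}n^{-\gamma/2}$. As $\sqrt n=sk^{1/6}$, this sum is $o(s/k)$ as well. ∎

*Step 5.* We now use the assumption of assertion (ii). It gives
$$\overline F(x)\le Cx^{-p},\qquad \lim_{n\to\infty}ks^2\overline F(xs)=\kappa x^{-p}\qquad(x>0).$$
Since $p<3$, the first bound and (2.1) imply
$$k\,\mathrm E\bigl(X_z^3\mathbf 1\{0<X_z\le xs\}\bigr)\le Cx^{3-p}s\qquad(x>0). \tag{2.2.12}$$
Let $Z(\theta)$ be the supremum (1.4) with each reward $w_m$ multiplied by $\theta$. Let $Z^\eta(\theta)$ be the same supremum restricted to the points with $w_m>\eta$.

**Proposition 2.2.5.** *For any positive $\eta$ and $\theta$, the variable $Z^\eta(\theta)$ is almost surely finite, and $\hat L(\xi+\theta T^\eta)$ converges to it in distribution.*

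**Proof.** For $z=(j,i)$, put $u_z=(j-b^2i)/s^2$, so that $|u_z|\le k^{1/3}$. Let $T^{\eta,M}$ be $T^\eta$ restricted to the sites with $|u_z|\le M$. Mark the position of each nonzero entry of $T^{\eta,M}$ with $X_z/s$. These marked points converge in distribution to the Poisson process of (1.4), restricted to $|x|\le M/2$ and $w>\eta$. That process has finitely many points, with distinct times. By Skorokhod's representation we may assume that the convergence is almost sure, and condition on the points.

As $T^{\eta,M}$ is nonnegative, the passage time for $\xi+\theta T^{\eta,M}$ is a maximum over the chains of these sites. Up to $O(\tau)$, the value of a chain is the sum of its rewards and of the passage times $L_\xi$ between its consecutive sites, the two corners included. The linear terms in (B4) add up to $2\sqrt{nk}+O(b)$ along every chain. So Proposition 2.1 shows that $\hat L(\xi+\theta T^{\eta,M})$ converges in distribution to the corresponding restriction of $Z^\eta(\theta)$. These restrictions increase to $Z^\eta(\theta)$ as $M$ tends to infinity. Both conclusions will thus follow from
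$$\lim_{M\to\infty}\limsup_{n\to\infty}\mathrm P\bigl\{\hat L(\xi+\theta T^\eta)\ne\hat L(\xi+\theta T^{\eta,M})\bigr\}=0. \tag{2.2.13}$$

At most $4ks^2$ sites have $|u_z|$ in a given unit interval. So, outside an event of probability at most $CM^{1-p}$, we have $X_z\le s\max(M,|u_z|)$ for all $z$. Assume this, and suppose that the two values in (2.2.13) differ. Take an optimal path for $\xi+\theta T^\eta$. Among its sites with $T_z^\eta>0$, let $z=(j,i)$ have the largest $u=|u_z|$. Then $u>M$, and all the entries of $T^\eta$ on the path are at most $us$. The weight of the path is therefore at most
$$L_x((1,1),z)+L_x(z,(n,k))+\theta us+2\tau, \tag{2.2.14}$$
where $x$ is $\xi+\theta T^\eta\mathbf 1\{T^\eta\le us\}$ with the reward at $z$ deleted.

For a fixed $z$, the variable (2.2.14) is independent of $T_z^\eta$, and restoring the deleted reward only increases it. Apply Proposition 2.2.4 with $\lambda=(1-\vartheta)/b$ to the first box, where $\vartheta=u_zk^{-1/3}/4$, and with $\lambda=1/b$ to the second. The two centerings $\lambda N+K/\lambda$ add up to at most
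$$2\sqrt{nk}+b-\vartheta\,\frac{j-b^2i}{b}+\frac{ib\,\vartheta^2}{1-\vartheta}\le2\sqrt{nk}+b-\frac{u^2s}{6}.$$
In both boxes, $|N-K/\lambda^2|\le Cus^2$. By (2.2.12) and Markov's inequality, if $M$ is large, (2.2.14) exceeds $2\sqrt{nk}-u^2s/12$ with probability at most $C(u^{-3/2}+u^{1-p})$.

The optimal weight is at least that for $\xi$. So the probability in (2.2.13) is at most
$$CM^{1-p}+\mathrm P\{\hat L(\xi)\le-M^2/12\}+Cks^2\overline F(\eta s)\sum_{m\ge M-1}\bigl(m^{-3/2}+m^{1-p}\bigr).$$
Since $\hat L(\xi)$ is tight and $p>2$, this proves (2.2.13). ∎

*Step 6.* Suppose for the moment that $Z(\theta)$ is almost surely finite for every positive $\theta$. Being convex in $\theta$, it is then continuous. Combine (2.3) with Proposition 2.2.5, and let $\eta$ and then $\epsilon$ tend to $0$. This gives
$$\liminf_{n\to\infty}\mathrm P\{\hat L(X')>x\}\ge\mathrm P\{Z>x\}.$$

For the opposite bound, convexity separates the two kinds of extreme weights. With $\theta=(1+\epsilon)/(1-\epsilon)$, (2.2) yields
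$$\hat L(X')\le(1-\epsilon)\,\hat L(\xi+\theta T^\eta)+\epsilon\,\hat L(\xi+3J^\eta/\epsilon).$$
Choose $\eta$ such that $\eta^{3-p}\le\epsilon^3$. By Proposition 2.2.4 with $\lambda=1/b$, and by (2.2.12), the positive part of $\hat L(\xi+3J^\eta/\epsilon)$ has mean at most a constant which does not depend on $\epsilon$. Since $Z^\eta(\theta)\le Z(\theta)$,
$$\limsup_{n\to\infty}\mathrm P\{\hat L(X')\ge x\}\le\mathrm P\{(1-\epsilon)Z(\theta)\ge x-\sqrt\epsilon\}+C\sqrt\epsilon .$$
Letting $\epsilon$ tend to $0$ bounds the left hand side by $\mathrm P\{Z\ge x\}$. Hence $\hat L(X')$ converges in distribution to $Z$.

We now check that $Z(\theta)$ is finite; by monotonicity we may take $\theta\ge1$. For $\eta<1$ we have $T^\eta\le T^1+J^1$, so
$$\hat L(\xi+\theta T^\eta)\le\tfrac12\hat L(\xi+2\theta T^1)+\tfrac12\hat L(\xi+2\theta J^1).$$
The right hand side does not depend on $\eta$. It is bounded above in probability by Propositions 2.2.4 and 2.2.5. Thus the variables $Z^\eta(\theta)$ are bounded above in probability uniformly in $\eta$, and their increasing limit $Z(\theta)$ is almost surely finite.

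Finally, let $\kappa>0$. By continuity, there is a constant $C_1$ such that, with probability at least $1/2$, we have $\mathcal L(0,0;\zeta)+\mathcal L(\zeta;0,1)\ge-C_1$ for all $\zeta$ in $[-1,1]\times[1/3,2/3]$. Independently, for large $x$, this rectangle carries a Poisson point of reward greater than $x+C_1$ with probability at least $cx^{-p}$. Hence $\mathrm P\{Z>x\}\ge cx^{-p}$, and Theorem 1.1 is proved. ∎
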